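\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Problem}
{\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}}
\newtheorem*{thmr}{Theorem R}
\newtheorem*{thmmv}{Theorem MV}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\K{{\mathbb K}}
\def\F{{\mathcal F}}
\def\PP{{\mathcal P}}
\def\ia{{\mathfrak a}}
\def\ib{{\mathfrak b}}
\def\nn{{\mathfrak n}}
\def\epsilon{\varepsilon}
\def\phi{\varphi}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\dist{\hbox{\tt dist}\,}

\title{Spectra of operators without invariant closed subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
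Read constructed a Banach space operator for which every non-zero vector is hypercyclic. We determine the spectra of such operators: they are exactly the connected compact subsets of the closed unit disk that meet the unit circle. In particular, such an operator can be invertible, and there is a linear differential equation $x'=Qx$ with bounded $Q$ all of whose non-zero solutions have dense range. The operators are multipliers of commutative Banach algebras. For the spectrum $\{1\}$ we obtain a Banach algebra $A\neq\{0\}$ and $a\in A$ such that $\{(1+a)^nx:n\geq 0\}$ is dense in $A$ for every non-zero $x\in A$.

We also construct, with no extra set-theoretic assumptions, a complete countably dimensional locally convex space supporting a hypercyclic operator. This settles a problem of Schenke and Shkarin.
\end{abstract}

\section{Introduction}\label{s1}

Vector spaces are complex unless stated otherwise, and topologies are Hausdorff. We write $\N=\{1,2,\dots\}$ and $\Z_+=\{0,1,\dots\}$. The continuous linear operators on a space $X$ form the algebra $L(X)$, the dual of $X$ is $X'$, and $\sigma(T)$ is the spectrum of a Banach space operator $T$. A {\it multiplier} of a commutative Banach algebra $A$ is an operator $T\in L(A)$ with $T(ab)=(Ta)b$ for all $a,b\in A$.

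A vector $x$ is {\it hypercyclic} for $T\in L(X)$ if $\{T^nx:n\in\Z_+\}$ is dense in $X$; see \cite{bm} for background. We call $T$ {\it hypertransitive} if $X\neq\{0\}$ and every non-zero vector is hypercyclic. Thus the only closed invariant subsets of a hypertransitive operator are $\varnothing$, $\{0\}$ and $X$.

In countable dimension these operators are plentiful. Grivaux \cite{gri} found one on every countably dimensional normed space. Schenke and Shkarin \cite{ss} found a hypercyclic operator on every countably dimensional metrizable locally convex space, and Shkarin \cite{orb} showed that it can be taken hypertransitive. The underlying reason is algebraic. The span of a dense orbit is a copy of the polynomial algebra on which the operator acts as multiplication by the variable, and each non-zero polynomial is a hypercyclic vector \cite{wen}. This says nothing about the vectors added by completion, and for Banach spaces even existence is a deep fact \cite{read88}.

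\begin{thmr} There is a hypertransitive operator on $\ell_1$.
\end{thmr}

Operators without non-trivial closed invariant subspaces go back to Enflo \cite{enflo} and Read, who also gave a quasinilpotent example \cite{read97}. See \cite{gr,menet} for later constructions. Mathur and Gupta \cite{mg} describe the Hilbert space example released by Anthropic in December 2026 and extend it to $L^p$. The preprint \cite{conv} treats invariant convex sets and alludes to a hypertransitive operator on Hilbert space, a construction we have not seen.

It is natural to ask which conditions on the spectrum force an operator to have a non-trivial closed invariant subset. A disconnected spectrum does, by the Riesz decomposition, and so does spectral radius less than $1$. Spectral radius greater than $1$ is covered by the following theorem of M\"uller and Vr\v sovsk\'y \cite{mv}.

\begin{thmmv} If $T$ is a Banach space operator and $\sum_{n=1}^\infty\|T^n\|^{-1}<\infty$, then $\|T^nx\|\to\infty$ for some vector $x$.
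\end{thmmv}

Our main result says that there are no further conditions.

\begin{theorem}\label{main} For a non-empty compact set $K\subset\C$, the following are equivalent:
\begin{itemize}\itemsep=-2pt
\item[\rm(\ref{main}.1)] $K$ is connected and $\max\{|\zeta|:\zeta\in K\}=1$;
\item[\rm(\ref{main}.2)] $K$ is the spectrum of a hypertransitive operator on some Banach space.
\end{itemize}
\end{theorem}

For example, $K$ may be the point $1$, the segment $[0,1]$ or the unit circle. We know of no earlier hypertransitive Banach space operator that is invertible. The theorem also settles the corresponding questions for invariant subspaces and for flows.

\begin{corollary}\label{cor} Let $L\subset\C$ be a non-empty compact set.
\begin{itemize}\itemsep=-2pt
\item[\rm(\ref{cor}.1)] $L$ is the spectrum of an operator without non-trivial closed invariant subspaces on some infinite dimensional Banach space if and only if $L$ is connected.
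\item[\rm(\ref{cor}.2)] There are a Banach space $X\neq\{0\}$ and $Q\in L(X)$ such that $\sigma(Q)=L$ and $\{e^{tQ}x:t\geq0\}$ is dense for every $x\neq 0$ if and only if $L$ is connected and $\max\{{\rm Re}\,\zeta:\zeta\in L\}=0$.
\end{itemize}
\end{corollary}

The substance of Theorem~\ref{main} lies in the next statement. It shows that both features of the countably dimensional examples, the multiplication and the density of all non-zero orbits, can be retained in a Banach space.

\begin{theorem}\label{alg} Let $K$ be a compact set satisfying {\rm(\ref{main}.1)}. Then there are a commutative Banach algebra $A$ with non-zero multiplication and a hypertransitive multiplier $T$ of $A$ such that $\sigma(T)=K$. If $K=\{1\}$, then $Tx=x+ax$ for a fixed $a\in A$.
\end{theorem}

The closest earlier result is due to Shkarin \cite{chaotic}, who constructed a Banach algebra in which the single orbit $\{(1+a)^na\}$ is dense. As a by-product, the algebras in Theorem~\ref{alg} have no non-trivial closed ideals; see Section~\ref{s7}.

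The proof borrows three ideas. Imposing relations on a polynomial algebra, with a common bound for the multipliers attached to nearby polynomials, comes from Enflo \cite{enflo}. The use of a bounded sequence of large powers comes from Read \cite{read88}. Quotients of $\ell_1$-algebras of power series, in which a generator is expressed through a large power on a connected open set, are used in \cite{chaotic}. What we add is a way to impose infinitely many relations at once by analytic continuation of families of characters (Lemma~\ref{act}).

Instead of completing a countably dimensional space, one may ask for it to be complete already. Whether such a space can support a hypercyclic operator is \cite[Problem~6.2]{ss}. Shkarin \cite{orb} gave an example under the Continuum Hypothesis. A short independent argument removes this assumption.

\begin{theorem}\label{count} Over $\R$ as well as over $\C$, there is a complete countably dimensional locally convex space supporting a hypertransitive operator.
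\end{theorem}

Sections~\ref{s2} and~\ref{s3} prepare the proof of Theorem~\ref{alg}, which is given in Section~\ref{s4}. Theorem~\ref{main} and Corollary~\ref{cor} are derived in Section~\ref{s5}. Section~\ref{s6} contains the proof of Theorem~\ref{count}, and Section~\ref{s7} collects remarks and questions.

\section{Families of characters}\label{s2}

Until the end of Section~\ref{s4}, $K$ is a fixed compact set satisfying (\ref{main}.1).

Let $\PP$ be the unital algebra of polynomials in the commuting {\it generators}
$$
\xi,\ y\quad\text{(of index $0$)}\qquad\text{and}\qquad g_i,\ v_i,\ w_i\quad\text{(of index $i\in\N$)}.
$$
Let $\PP_n$ consist of the polynomials in the generators of index at most $n$. The norm of a polynomial is the sum of the moduli of its coefficients, and $\F$ is the Banach algebra obtained by completing $\PP$. Put $z=4\xi$, so that $\PP_0=\C[z,y]$, and let
$$
\ia=\{u\in\C[z,y]:u(\kappa,0)=0\ \text{for all}\ \kappa\in K\}.
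$$
Let $\ib$ be the ideal of $\PP$ generated by $\ia$ and all the $w_i$. We fix the following data.
\begin{itemize}\itemsep=-1pt
\item A dense sequence $\{u_k\}_{k\in\N}$ in $\ia$.
\item A map $s\mapsto k(s)$ from $\N$ to $\N$ which takes every value infinitely often and satisfies $k(s)\leq s$.
\item A partition of $\N$ into infinite sets $N_s$, $s\in\N$. The {\it level} of $i\in N_s$ is $\ell(i)=k(s)$.
\item Elements $x_i\in\ib\cap\PP_{i-1}$ with $\|x_i\|\leq1$ such that, for every $s$, the set $\{x_i:i\in N_s,\ i>s\}$ is dense in the unit ball of $\ib$.
\end{itemize}
To obtain the $x_i$, list a dense sequence of that ball along each $N_s$, inserting zeros to delay its terms as necessary. Finally, set
$$
e_i=u_{\ell(i)}+w_i/\ell(i).
$$

We are going to impose the relations $z^{n_i}=M_iv_i$ and $M_iv_ix_i=e_i$ for many $i$. They say that a power of $z$ of norm at most $M_i$ sends $x_i$ to within $1/\ell(i)$ of $u_{\ell(i)}$. The difficulty is to impose enough of them while keeping a non-zero quotient. The next definition describes an intermediate stage of this process.

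\begin{definition} A {\it scheme} $S$ consists of:
\begin{itemize}\itemsep=-2pt
\item a number $m\in\N$;
\item a set $I\subseteq\{i:\ell(i)\leq m\}$ and numbers $M_i\geq4$ for $i\in I$;
\item a set $B\subseteq I\cap\{1,\dots,m\}$ and numbers $n_i\in\N$ for $i\in B$;
\item rational functions $\gamma_i$, $i\in\N$, all but finitely many equal to $0$, with $|\gamma_i|<\frac12$ on $K$.
\end{itemize}
\end{definition}

Let $S$ be a scheme and $p=(\zeta,\eta,t)\in\C\times\C\times\ell_\infty$, where $\zeta$ is not a pole of any $\gamma_i$. Write $\tau_i=\zeta^{n_i}$ for $i\in B$ and $\tau_i=t_i$ for $i\notin B$. Define a unital homomorphism $\chi=\chi_p^S:\PP\to\C$ by $\chi(z)=\zeta$, $\chi(y)=\eta$, $\chi(g_i)=\gamma_i(\zeta)$ and, recursively in $i$,
\begin{equation}\label{chi}
\begin{array}{lll}
\chi(v_i)=0,&\chi(w_i)=0&\text{if $\ell(i)>m$},\\[2pt]
\chi(v_i)=0,&\chi(e_i)=t_i&\text{if $\ell(i)\leq m$ and $i\notin I$},\\[2pt]
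\chi(v_i)=\tau_i/M_i,\quad&\chi(e_i)=\tau_i\chi(x_i)\quad&\text{if $i\in I$}.
\end{array}
\end{equation}
Here $\chi(e_i)$ determines $\chi(w_i)$, since $w_i=\ell(i)(e_i-u_{\ell(i)})$. Observe that
\begin{equation}\label{local}
\text{the restriction of $\chi^S_p$ to $\PP_n$ depends only on $S$ and $\zeta,\eta,t_1,\dots,t_n$.}
\end{equation}

For $\rho>0$, let
$$
U_\rho=\{\zeta\in\C:\dist(\zeta,K)<\rho\ \text{and}\ |\zeta^{n_i}|<2\ \text{for all}\ i\in B\}.
$$
This open set contains the connected set $K$ and is a union of convex sets, each of which meets $K$. Hence $U_\rho$ is connected.

Write $x_i=x_i'+x_i''$, where $x_i''$ collects the terms containing some $w_j$. Then $\|x_i''\|\leq1$, and $x_i'$ is a finite sum $\sum_\nu a_{i,\nu}b_{i,\nu}$ with $a_{i,\nu}\in\ia$ and $b_{i,\nu}\in\PP_{i-1}$. Let $\alpha_m(\rho)$ be the maximum, over $\dist(\zeta,K)\leq\rho$ and $|\eta|\leq\rho$, of the quantities
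$$
\rho,\qquad |u_k(\zeta,\eta)|\ \ (k\leq m),\qquad \sum_\nu|a_{i,\nu}(\zeta,\eta)|\,\|b_{i,\nu}\|\ \ (i\leq m).
$$
By the definition of $\ia$, $\alpha_m(\rho)\to0$ as $\rho\to0$. We call $\rho$ {\it admissible} for $S$ if
$$
(5m)^m\alpha_m(\rho)\leq\tfrac12\quad\text{and}\quad|\gamma_i(\zeta)|\leq\tfrac12\ \ \text{whenever $i\in\N$ and $\dist(\zeta,K)<\rho$}.
$$
Every sufficiently small $\rho$ is admissible. Admissibility depends only on $m$ and the $\gamma_i$, and it implies $\rho\leq\frac1{10m}$.

\begin{lemma}\label{bound} Let $\rho$ be admissible for $S$ and let $p=(\zeta,\eta,t)$, where $\zeta\in U_\rho$, $|\eta|<\rho$ and $\|t\|_\infty<\rho$. Then $|\chi_p^S|\leq\frac12$ on all generators. In particular, $\chi_p^S$ extends to a character of $\F$.
\end{lemma}

\begin{proof} The bound is clear for $\xi,y,g_i,v_i$. Write $\chi=\chi^S_p$ and $\alpha=\alpha_m(\rho)$. We show by induction that $|\chi(w_i)|\leq(5m)^{\min\{i,m\}}\alpha$. We may assume that $\ell(i)\leq m$, and then $|\chi(w_i)|\leq m(|\chi(e_i)|+\alpha)$.

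If $i\leq m$, the induction hypothesis gives $|\chi(x_i')|\leq\alpha$ and $|\chi(x_i'')|\leq(5m)^{i-1}\alpha$. By (\ref{chi}), $|\chi(e_i)|\leq2\alpha+2(5m)^{i-1}\alpha$, and so $|\chi(w_i)|\leq(5m)^i\alpha$. If $i>m$, then $i\notin B$ and $|\chi(x_i)|\leq1$. Hence $|\chi(e_i)|\leq\rho\leq\alpha$ and $|\chi(w_i)|\leq2m\alpha$.
\end{proof}

Put $c_i=2$ for $i\leq m$ and $c_i=\frac1{2m}$ for $i>m$. Under the assumptions of Lemma~\ref{bound} we have $|\tau_i|\leq c_i$ for all $i$.

\begin{lemma}\label{stab} For each $m\in\N$ there is $C_m>0$ with the following property. Let $Z$ be a non-empty finite set, and for $\beta\in Z$ let $\chi_\beta,\chi'_\beta$ be characters of $\F$ bounded by $\frac12$ on the generators. Set
$$
d(x)=\frac1{|Z|}\sum_{\beta\in Z}|\chi_\beta(x)-\chi'_\beta(x)|.
$$
Suppose that $d\leq\delta$ on $\xi$, $y$ and all $g_i,v_i$, that $d(w_i)=0$ if $\ell(i)>m$, and that $d(e_i)\leq\delta+c_id(x_i)$ if $\ell(i)\leq m$. Then $d(x)\leq C_m\delta\|x\|$ for every $x\in\F$.
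\end{lemma}

\begin{proof} Let $\theta_i$ be the maximum of the seminorm $d$ on the generators of index at most $i$. For a monomial $b\in\PP_i$ of degree $r$, changing one factor at a time gives $d(b)\leq r2^{1-r}\theta_i\leq\theta_i$. Thus $d(x)\leq\theta_i\|x\|$ on $\PP_i$. In particular, $d(u_k)\leq\delta\|u_k\|$ and $d(x_i)\leq\theta_{i-1}$. With $C=m(1+\max_{k\leq m}\|u_k\|)$, we obtain
$$
\theta_0\leq\delta\quad\text{and}\quad\theta_i\leq\max\{\theta_{i-1},\,C\delta+mc_i\theta_{i-1}\}.
$$
The first $m$ steps give $\theta_m\leq C_m\delta$ for some $C_m\geq2C$ depending only on $m$. Since $mc_i=\frac12$ for $i>m$, this bound persists for all later $\theta_i$.
\end{proof}

We need to handle many characters simultaneously. They are indexed by the set
$$
\Lambda_m=\{\infty\}\cup\{(k,n)\in\N^2:k\leq m\leq n\}.
$$
We say that $i\in\N$ is {\it switched off} in $(k,n)$ if $i>n$ and $\ell(i)\leq k$. No index is switched off in $\infty$. Let $E_m$ be the Banach space, with the supremum norm, of bounded arrays $\omega=(\zeta,\eta,t)$, where $t=(t_i^\lambda)_{i\in\N,\,\lambda\in\Lambda_m}$, such that
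\begin{equation}\label{array}
t_i^{(k,n)}=t_i^\infty\ \ \text{for $i\leq n$},\qquad t_i^\lambda=0\ \ \text{if $i$ is switched off in $\lambda$}.
\end{equation}
Write $\omega^\lambda=(\zeta,\eta,(t_i^\lambda)_{i\in\N})$. For $\rho$ admissible for $S$, consider the connected open set
$$
\Omega_\rho(S)=\Bigl\{\omega\in E_m:\zeta\in U_\rho,\ |\eta|<\rho,\ \sup_{i,\lambda}|t_i^\lambda|<\rho\Bigr\}
$$
and the map
$$
\Phi_S:\Omega_\rho(S)\to Y_m=\ell_\infty(\Lambda_m,\F'),\qquad\Phi_S(\omega)=(\chi^S_{\omega^\lambda})_{\lambda\in\Lambda_m}.
$$
By Lemma~\ref{bound}, $\Phi_S$ is bounded. The functions $\omega\mapsto\chi^S_{\omega^\lambda}(x)$ with $x\in\PP$ are holomorphic, and the functionals $f\mapsto f^\lambda(x)$ with $x\in\PP$, $\|x\|\leq1$ form a norming set for $Y_m$. By the usual argument with Cauchy's estimates, $\Phi_S$ is holomorphic, and in particular norm continuous.

We repeatedly use the uniqueness theorem in the following form. If a holomorphic map on a connected open set takes values in a closed linear subspace $W$ on a non-empty open subset, or on an arc in the case of a planar domain, then all its values lie in $W$.

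Let $V(S)$ be the closed linear span of $\Phi_S(\Omega_\rho(S))$ in $Y_m$. By the uniqueness theorem,
\begin{equation}\label{open}
\text{$V(S)$ is the closed span of $\Phi_S(O)$ for every non-empty open $O\subseteq\Omega_\rho(S)$.}
\end{equation}
Therefore $V(S)$ does not depend on the admissible $\rho$. By (\ref{local}) and (\ref{array}),
\begin{equation}\label{agree}
f^{(k,n)}=f^\infty\ \text{on}\ \PP_n\qquad\text{for $f\in V(S)$ and $(k,n)\in\Lambda_m$}.
\end{equation}

\section{Changing a scheme}\label{s3}

Let $S$ and $S_n$ be schemes with the same $m$. We write $S_n\to S$ if $\dist(f,V(S_n))\to0$ for every $f\in V(S)$. In each proof of such a statement, $W$ denotes the closed linear subspace
$$
W=\{f\in Y_m:\dist(f,V(S_n))\to0\}.
$$
By (\ref{open}), it suffices to show that $\Phi_S$ maps some non-empty open set into $W$.

\begin{lemma}\label{anti} Let $\Delta\subseteq\C^r$ be open and connected, and let $H$ be a set of non-zero holomorphic functions on $\Delta$ which is compact for locally uniform convergence. For every closed cube $D\subset\Delta$ with non-empty interior and every $\epsilon>0$, there are $\delta>0$ and a non-empty finite set $Z\subset D$ such that
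$$
|\{\beta\in Z:|h(\beta)|<\delta\}|\leq\epsilon|Z|\quad\text{for every $h\in H$.}
$$
\end{lemma}

\begin{proof} Give $D$ the normalized Lebesgue measure. The zero set of $h\in H$ is null, so $\{|h|<3\delta_h\}$ has measure at most $\epsilon$ for some $\delta_h>0$. The same bound holds for $\{|h_1|<2\delta_h\}$ whenever $|h_1-h|<\delta_h$ on $D$. By compactness, there is $\delta>0$ such that $\{|h|<2\delta\}$ has measure at most $\epsilon$ for all $h\in H$.

Since $H$ is equicontinuous on $D$, we can divide $D$ into equal cubes on each of which every $h\in H$ oscillates by less than $\delta$. Let $Z$ be the set of their centers. If $|h|<\delta$ at a center, then $|h|<2\delta$ on the corresponding cube, and the estimate follows.
\end{proof}

The next lemma is the main step. It imposes the relations $M_iv_ix_i=e_i$ for a possibly infinite set of indices, with a common value of $M_i$.

\begin{lemma}\label{act} Let $S$ be a scheme, $k\leq m$ and $J\subseteq\{i:i>m,\ \ell(i)=k\}\setminus I$. Suppose that there are a finite set $G\subset V(S)$ and $c>0$ such that for every $i\in J$,
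\begin{equation}\label{hyp}
|f^{(k,m)}(x_ib)|\geq c\quad\text{for some $f\in G$ and some monomial $b$.}
\end{equation}
For $n\geq4$, let $S_n$ be obtained from $S$ by adding $J$ to $I$, with $M_i=n$ for $i\in J$. Then $S_n\to S$.
\end{lemma}

\begin{proof} We may assume that $J\neq\varnothing$. Fix an admissible $\rho$ and write $\Omega=\Omega_\rho(S)=\Omega_\rho(S_n)$, $\Phi=\Phi_S$ and $\chi_p=\chi_p^S$. Split each $\omega\in E_m$ as $\omega^\circ+\omega^+$, where $\omega^+$ retains the coordinates $t_i^\lambda$ with $i\in J$ and $\omega^\circ$ retains all the others. Both parts belong to $E_m$. Call $\omega\in\Omega$ {\it regular} if there is $\delta>0$ such that
$$
|\chi_{(\omega^\circ)^\lambda}(x_i)|\geq\delta\quad\text{whenever $i\in J$ and $t_i^\lambda\neq0$}.
$$

{\bf Step 1:} $\Phi(\omega)\in W$ for every regular $\omega$.

Put $\omega_\theta=\omega^\circ+\theta\omega^+$. The map $\theta\mapsto\Phi(\omega_\theta)$ is holomorphic on a disk about $0$ of radius greater than $1$. By the uniqueness theorem, it is enough to show that $\Phi(\omega_\theta)\in W$ for small $|\theta|$. Since $\Phi$ is continuous and $\|x_i\|\leq1$, we may therefore assume that $|\theta|\leq\delta/2$ and that $|\chi_{\omega_\theta^\lambda}(x_i)|\geq\delta/2$ whenever $i\in J$ and $t_i^\lambda\neq0$.

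Form $\widehat\omega$ from $\omega_\theta$ by replacing, for $i\in J$, the coordinate $\theta t_i^\lambda$ by
$$
\widehat t_i^{\,\lambda}=\theta t_i^\lambda/\chi_{\omega_\theta^\lambda}(x_i)\qquad(\widehat t_i^{\,\lambda}=0\ \text{if}\ t_i^\lambda=0).
$$
By (\ref{local}), this preserves (\ref{array}). Also $|\widehat t_i^{\,\lambda}|\leq|t_i^\lambda|$, so $\widehat\omega\in\Omega$.

Fix $\lambda$ and compare $\chi=\chi^S_{\omega_\theta^\lambda}$ with $\chi'=\chi^{S_n}_{\widehat\omega^\lambda}$. For $i\in J$,
$$
\chi(e_i)=\widehat t_i^{\,\lambda}\chi(x_i),\qquad\chi'(e_i)=\widehat t_i^{\,\lambda}\chi'(x_i),\qquad|\chi(v_i)-\chi'(v_i)|\leq1/n.
$$
For $i\notin J$, both characters obey the same line of (\ref{chi}) with the same parameters. Lemma~\ref{stab} with a one-point $Z$ gives $\|\chi-\chi'\|\leq C_m/n$. Thus $\|\Phi(\omega_\theta)-\Phi_{S_n}(\widehat\omega)\|\leq C_m/n$, and $\Phi(\omega_\theta)\in W$.

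\smallskip
Now choose an open disk in $U_\rho$, and let $O$ consist of those $\omega\in\Omega$ whose coordinate $\zeta$ lies in this disk. The set $O$ is open and convex.

{\bf Step 2:} there are $\omega_1,\dots,\omega_r\in O$ with $\omega_\nu^+=0$ and $c'>0$ such that
\begin{equation}\label{wit}
\max_\nu|\chi_{\omega_\nu^\lambda}(x_i)|\geq c'\quad\text{whenever $i\in J$ is not switched off in $\lambda$.}
\end{equation}

By (\ref{open}), there are $\widetilde\omega_1,\dots,\widetilde\omega_r\in O$ such that each $f\in G$ is within $c/2$ of a linear combination of the $\Phi(\widetilde\omega_\nu)$. Put $p_\nu=\widetilde\omega_\nu^{(k,m)}$. For a monomial $b$ we have $\|x_ib\|\leq1$ and $|\chi_{p_\nu}(x_ib)|\leq|\chi_{p_\nu}(x_i)|$. Hence (\ref{hyp}) provides $c'>0$ with $\max_\nu|\chi_{p_\nu}(x_i)|\geq c'$ for all $i\in J$.

Let $\omega_\nu^\lambda$ be $p_\nu$ with the coordinates switched off in $\lambda$ replaced by $0$. This defines $\omega_\nu\in O$. Every index in $J$ is switched off in $(k,m)$, so $\omega_\nu^+=0$.

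Suppose that $i\in J$ is not switched off in $\lambda$. We claim that $\omega_\nu^\lambda$ and $p_\nu$ have the same coordinates with indices $j<i$. Only an index $j$ switched off in $\lambda=(k',n')$ needs checking. In that case $i>j>n'\geq m$ and $\ell(j)\leq k'$. Since $i$ is not switched off, $k'<\ell(i)=k$. Therefore $j$ is switched off in $(k,m)$ too, and the $j$-th coordinate of $p_\nu$ is already $0$. The claim and (\ref{local}) give (\ref{wit}).

\smallskip
{\bf Step 3:} $\Phi(\omega)\in W$ for every $\omega=(\zeta,\eta,t)\in O$.

For $\beta\in\C^r$, put $\pi(\beta)=\omega^\circ+\sum_\nu\beta_\nu(\omega_\nu-\omega^\circ)$. The set $\Delta=\pi^{-1}(O)$ is open and convex, and it contains $0$ and the standard basis vectors. For $\beta\in\Delta$ we have $\pi(\beta)^+=0$ and $\pi(\beta)+\omega^+\in O$.

Let $H$ be the set of holomorphic functions on $\Delta$ which are bounded by $1$ and have modulus at least $c'$ at one of the standard basis vectors. By Montel's theorem, $H$ is compact. By (\ref{array}) and (\ref{wit}), the function
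$$
h_{i,\lambda}(\beta)=\chi_{\pi(\beta)^\lambda}(x_i)
$$
belongs to $H$ whenever $i\in J$ and $t_i^\lambda\neq0$.

Let $\epsilon>0$. Choose a cube $D\subset\Delta$ about $0$ on which $\|\Phi(\pi(\beta)+\omega^+)-\Phi(\omega)\|\leq\epsilon$, and take $Z$ and $\delta$ from Lemma~\ref{anti}. For $\beta\in Z$, form $\pi^*(\beta)$ from $\pi(\beta)+\omega^+$ by replacing $t_i^\lambda$ by $0$ whenever $i\in J$ and $|h_{i,\lambda}(\beta)|<\delta$. If $\lambda=(k',n')$ and $i\leq n'$, then $h_{i,\lambda}=h_{i,\infty}$ by (\ref{local}), so (\ref{array}) is preserved. Thus $\pi^*(\beta)$ is a regular point of $\Omega$, and $\Phi(\pi^*(\beta))\in W$ by Step~1.

Fix $\lambda$ and apply Lemma~\ref{stab} to the $\lambda$-components of $\Phi(\pi(\beta)+\omega^+)$ and $\Phi(\pi^*(\beta))$, $\beta\in Z$. For $i\in J$, the coordinate $t_i^\lambda$ is changed for at most $\epsilon|Z|$ values of $\beta$, so $d(e_i)\leq\epsilon$. All other parameters are unchanged. Hence $d(e_i)\leq c_id(x_i)$ for the remaining $i$ with $\ell(i)\leq m$, and $d$ vanishes on $\xi,y,g_i,v_i$. The lemma yields $d(x)\leq C_m\epsilon\|x\|$. This holds for every $\lambda$, and consequently
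$$
\Bigl\|\Phi(\omega)-\frac1{|Z|}\sum_{\beta\in Z}\Phi(\pi^*(\beta))\Bigr\|\leq(C_m+1)\epsilon.
$$
Since $\epsilon$ is arbitrary, $\Phi(\omega)\in W$.
\end{proof}

The following lemma turns one of the elements $M_iv_i$ into a power of $z$. This is where we use that $K$ meets the unit circle.

\begin{lemma}\label{tie} Let $S$ be a scheme with $m\in I\setminus B$. Let $S_n$ be obtained from $S$ by adding $m$ to $B$, with $n_m=n$. Then $S_n\to S$.
\end{lemma}

\begin{proof} Fix $\rho$ admissible for $S$, and hence for every $S_n$. Let $\omega=(\zeta,\eta,t)\in\Omega_\rho(S)$ satisfy $t_m^\infty\neq0$. By (\ref{array}), $t_m^\lambda=t_m^\infty$ for all $\lambda\in\Lambda_m$.

Assume first that $|\zeta|=1$. There are $n$-th roots $\zeta_n$ of $t_m^\infty$ with $\zeta_n\to\zeta$. As $|\zeta_n^n|<2$, the point $\omega_n=(\zeta_n,\eta,t)$ lies in $\Omega_\rho(S_n)$ for large $n$. By (\ref{chi}),
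$$
\Phi_{S_n}(\omega_n)=\Phi_S(\omega_n)\to\Phi_S(\omega).
$$
Hence $\Phi_S(\omega)\in W$. The domain $U_\rho$ of the scheme $S$ contains an arc of the unit circle, so the uniqueness theorem in the variable $\zeta$ removes the assumption $|\zeta|=1$. Thus $\Phi_S$ maps the open set $\{\omega\in\Omega_\rho(S):t_m^\infty\neq0\}$ into $W$.
\end{proof}

\begin{lemma}\label{res} Let $S$ be a scheme with $\gamma_m=0$, and let $\mu\in\C$ and $R>0$ satisfy $\dist(\mu,K)>2R$. Let $S_n$ be obtained from $S$ by setting $\gamma_m(\zeta)=R^n(\zeta-\mu)^{-n}$. Then $S_n\to S$.
\end{lemma}

\begin{proof} Take $\rho<\dist(\mu,K)-2R$ admissible for $S$. It is admissible for every $S_n$, and the new $\gamma_m$ is bounded by $2^{-n}$ on $U_\rho$. By Lemma~\ref{stab}, $\|\Phi_{S_n}(\omega)-\Phi_S(\omega)\|\leq C_m2^{-n}$ for all $\omega\in\Omega_\rho(S)$.
\end{proof}

\begin{lemma}\label{wake} Let $S^+$ be obtained from a scheme $S$ by replacing $m$ by $m+1$. For every $f\in V(S)$ and $\epsilon>0$, there is $h\in V(S^+)$ such that $\|h^\lambda-f^\lambda\|\leq\epsilon$ for all $\lambda\in\Lambda_m\cap\Lambda_{m+1}$.
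\end{lemma}

\begin{proof} Take $\rho'$ admissible for $S^+$ and then $\rho$ admissible for $S$ with $\alpha_{m+1}(\rho)<\rho'$. It suffices to find, for each $\omega=(\zeta,\eta,t)\in\Omega_\rho(S)$, a point $\widehat\omega=(\zeta,\eta,\widehat t\,)\in\Omega_{\rho'}(S^+)$ such that $\Phi_S(\omega)$ and $\Phi_{S^+}(\widehat\omega)$ agree on $\Lambda_m\cap\Lambda_{m+1}$.

For $\lambda$ in this intersection, put $\widehat t_i^{\,\lambda}=u_{m+1}(\zeta,\eta)$ if $\ell(i)=m+1$, and $\widehat t_i^{\,\lambda}=t_i^\lambda$ otherwise. For $\lambda=(m+1,n)$, put $\widehat t_i^{\,\lambda}=\widehat t_i^{\,\infty}$ if $i\leq n$, and $\widehat t_i^{\,\lambda}=0$ otherwise. Then (\ref{array}) holds and $\widehat\omega\in\Omega_{\rho'}(S^+)$. For $\lambda\in\Lambda_m\cap\Lambda_{m+1}$, the new character still vanishes on $v_i$ and $w_i$ when $\ell(i)=m+1$. By (\ref{chi}), it coincides with the old one.
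\end{proof}

\section{Proof of Theorem~\ref{alg}}\label{s4}

\subsection{The construction}

Choose a sequence $\{\kappa_j\}_{j\in\N}$ in $K$ such that every point of $K$ is the limit of a subsequence. Cover $\C\setminus K$ by open disks with centers $\mu_s$ and radii $R_s$, $s\in\N$, where $\dist(\mu_s,K)>2R_s$.

We construct inductively schemes $S^s$ with $m=s$ and elements $f_{j,s}\in V(S^s)$ for $j\leq s$. In $S^s$ we shall have $I\subseteq N_1\cup\dots\cup N_{s-1}$, $B\subseteq\{1,\dots,s-1\}$ and $\gamma_i=0$ for $i\geq s$. These requirements determine $S^1$.

Suppose that $S^s$ and $f_{j,s}$ for $j<s$ are given. Take $\rho$ admissible for $S^s$ and $0<\eta_s<\rho$, and put
$$
f_{s,s}=\Phi_{S^s}(\kappa_s,\eta_s,0).
$$
Then define
\begin{equation}\label{js}
J_s=\bigl\{i\in N_s:i>s\ \text{and}\ |f_{j,s}^{(k(s),s)}(x_ib)|>1/s\ \text{for some $j\leq s$ and some monomial $b$}\bigr\}.
\end{equation}
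The scheme $S^{s+1}$ is the result of four consecutive changes.
\begin{itemize}\itemsep=-2pt
\item[(a)] Add $J_s$ to $I$, with a common value $M_i=M(s)$ (Lemma~\ref{act}).
\item[(b)] If $s\in I$, add $s$ to $B$, with an exponent $n_s$ (Lemma~\ref{tie}).
\item[(c)] Set $\gamma_s(\zeta)=R_s^{d_s}(\zeta-\mu_s)^{-d_s}$, where $d_s\in\N$ (Lemma~\ref{res}).
\item[(d)] Replace $m=s$ by $s+1$ (Lemma~\ref{wake}).
\end{itemize}
At each change we replace the $s$ current elements by close approximations from the new space $V$. Choosing $M(s)$, $n_s$ and $d_s$ large enough, in this order, we obtain $f_{j,s+1}\in V(S^{s+1})$ such that
\begin{equation}\label{step}
\|f_{j,s+1}^\lambda-f_{j,s}^\lambda\|\leq2^{-s-1}\eta_j^2\quad\text{for $j\leq s$ and $\lambda\in\Lambda_s\cap\Lambda_{s+1}$}.
\end{equation}
This completes the induction. Every $i\in J_s$ exceeds $s$, and so it is added to $B$ at stage $i$.

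By (\ref{step}), $f_{j,s}^\infty$ converges in norm to some $f_j\in\F'$ as $s\to\infty$. The character $\psi_j=f_{j,j}^\infty$ satisfies
\begin{equation}\label{near}
\psi_j(z)=\kappa_j,\qquad\psi_j(y)=\eta_j,\qquad\|f_j-\psi_j\|\leq2^{-j}\eta_j^2.
\end{equation}
We also have
\begin{equation}\label{weak}
\lim_{s\to\infty}f_{j,s}^{(k,s)}(x)=f_j(x)\quad\text{for all $j,k\in\N$ and $x\in\F$}.
\end{equation}
Indeed, let $s_0=\max\{j,k\}$. For $s\geq s_0$, the pair $(k,s)$ belongs to each of $\Lambda_{s_0},\dots,\Lambda_s$. By (\ref{step}), $\|f_{j,s}^{(k,s)}\|\leq\|f_{j,s_0}\|+1$, a bound independent of $s$. By (\ref{agree}), the convergence in (\ref{weak}) holds on the dense subspace $\PP$, and therefore everywhere.

Consider the closed ideal
$$
\nn=\{x\in\F:f_j(xb)=0\ \text{for all $j\in\N$ and $b\in\F$}\}.
$$
Each of the elements
\begin{equation}\label{rel}
M(s)v_ix_i-e_i,\qquad M(s)v_i-z^{n_i},\qquad(z-\mu_s)^{d_s}g_s-R_s^{d_s}\qquad(s\in\N,\ i\in J_s)
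\end{equation}
is annihilated by all characters of all sufficiently late schemes. So its multiples are annihilated by every $f_j$, and it belongs to $\nn$.

Let $\overline\ib$ be the closure of $\ib$ in $\F$. Consider the commutative Banach algebra
$$
X=\overline\ib/(\overline\ib\cap\nn),
$$
and write $[x]$ for the class of $x\in\overline\ib$. The formula $b\cdot[x]=[bx]$ defines a contractive action of $\F$ on $X$, in which $\nn$ acts as zero. Let $A$ be the closure of $\{[u]:u\in\ia\}$ in $X$. It is a closed subalgebra, invariant under the action of $z$. Define the multiplier $T$ of $A$ by $Ta=z\cdot a$.

By (\ref{near}), $f_1(y^2)\neq0$. Since $y\in\ia$, the multiplication of $A$ is non-zero. If $K=\{1\}$, then $z-1\in\ia$, and $T-I$ is multiplication by the element $[z-1]$ of $A$.

\subsection{Every non-zero vector is hypercyclic}

Let $a\in A\setminus\{0\}$. After scaling, we may assume that $a=[x]$ with $x\in\overline\ib$ and $\|x\|\leq1$. Since $x\notin\nn$, there are $j$ and a monomial $b$ with $f_j(xb)\neq0$.

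Fix $k\in\N$. By (\ref{weak}), there is $s\geq j$ such that $k(s)=k$ and $|f_{j,s}^{(k,s)}(xb)|>1/s$. By the choice of the $x_i$, there is $i\in N_s$ with $i>s$ and with $x_i$ so close to $x$ that
$$
|f_{j,s}^{(k,s)}(x_ib)|>1/s\quad\text{and}\quad M(s)\|x-x_i\|\leq1/k.
$$
By (\ref{js}), $i\in J_s$. Since the elements (\ref{rel}) lie in $\nn$,
$$
T^{n_i}a=[M(s)v_ix]=[u_k]+\tfrac1k[w_i]+[M(s)v_i(x-x_i)].
$$
Hence $\|T^{n_i}a-[u_k]\|\leq2/k$. Every tail of the sequence $\{[u_k]\}$ is dense in $A$, so the orbit of $a$ is dense in $A$.

\subsection{The spectrum}

Let $\psi$ be a character of the unital Banach algebra $\F/\nn$. As $|\psi(g_s+\nn)|\leq1$, the last relation in (\ref{rel}) gives $|\psi(z+\nn)-\mu_s|\geq R_s$ for every $s$. Hence the spectrum of $z+\nn$ is contained in $K$. For $\mu\notin K$, the element $z-\mu$ therefore acts invertibly on $X$, and $T-\mu I$ is bounded below on $A$. Its range is a non-zero closed $T$-invariant subspace, so it equals $A$. Thus $\sigma(T)\subseteq K$.

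Each $f_j$ vanishes on $\nn$ and so induces a functional $\phi_j\in A'$. By (\ref{near}), $\|\phi_j\|\geq|f_j(y)|\geq\eta_j/2$. For $[x]\in A$,
$$
\phi_j((T-\kappa_jI)[x])=(f_j-\psi_j)((z-\kappa_j)x).
$$
Since $\|z-\kappa_j\|\leq5$, it follows from (\ref{near}) that
$$
\|(T'-\kappa_jI)\phi_j\|\leq5\cdot2^{-j}\eta_j^2\leq10\cdot2^{-j}\|\phi_j\|.
$$
Hence every subsequential limit of $\{\kappa_j\}$ is an approximate eigenvalue of the dual operator $T'$. This gives $K\subseteq\sigma(T)$ and finishes the proof of Theorem~\ref{alg}.

\section{Proofs of Theorem~\ref{main} and Corollary~\ref{cor}}\label{s5}

The implication (\ref{main}.1)$\Longrightarrow$(\ref{main}.2) is contained in Theorem~\ref{alg}. Conversely, let $T$ be a hypertransitive Banach space operator. If $\sigma(T)$ were disconnected, a Riesz projection would give a non-trivial closed invariant subspace. If the spectral radius were less than $1$, every orbit would tend to $0$. If it were greater than $1$, Theorem~MV would give an orbit tending to infinity. All three are impossible, which proves Theorem~\ref{main}.

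In (\ref{cor}.1), necessity again follows from the Riesz decomposition. If $L$ is connected, write $L=\alpha K+\beta$, where $\alpha\neq0$ and $K$ satisfies (\ref{main}.1). Take $T$ from Theorem~\ref{alg}. The space is infinite dimensional because $T$ is hypercyclic, and $\alpha T+\beta I$ has the required properties.

To prove (\ref{cor}.2), let $L$ be connected with $\max{\rm Re}\,L=0$. Choose $\delta>0$ such that $\delta L$ lies in the strip $|{\rm Im}\,\zeta|<\pi$, and take a hypertransitive $T$ with $\sigma(T)=\exp(\delta L)$. Using the principal branch of the logarithm, put $Q=\delta^{-1}\log T$. Then $\sigma(Q)=L$ and $e^{n\delta Q}=T^n$, so every non-zero forward trajectory is dense.

Conversely, suppose that all non-zero forward trajectories of $e^{tQ}$ are dense. Riesz subspaces of $Q$ are invariant under $e^{tQ}$, so $\sigma(Q)$ is connected. If $\max{\rm Re}\,\sigma(Q)<0$, all forward trajectories are bounded. If this maximum is positive, Theorem~MV gives $x$ with $\|e^{nQ}x\|\to\infty$. Then $\|e^{tQ}x\|\to\infty$, and the forward trajectory of $x$ stays away from $0$. Hence the maximum is $0$.

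\section{Proof of Theorem~\ref{count}}\label{s6}

Let $\K$ be $\R$ or $\C$ and $E=\K[z]$. Choose a sequence $\{q_k\}_{k\in\N}$ in $E$ in which every polynomial with rational (or Gaussian rational) coefficients occurs for a set of $k$ of positive density. For instance, let $q_k$ be the $r$-th such polynomial when $k$ is an odd multiple of $2^{r-1}$. Choose $n_k\in\N$ with $\deg q_k<n_k$ and $n_k+k<n_{k+1}$. Put
$$
b_{n_k+j}=z^j(z^{n_k}-q_k)\ \ \text{for $0\leq j\leq k$},\qquad b_n=z^n\ \ \text{for all other $n\in\Z_+$}.
$$
Since $\deg b_n=n$, the $b_n$ form a Hamel basis of $E$.

Call $w:\Z_+\to[0,\infty)$ a {\it weight} if, for every $j\in\Z_+$, the set $\{k:w(n_k+j)\neq0\}$ has density zero. Finitely supported non-negative functions are weights, and so are finite sums of weights. Thus the seminorms
$$
p_w\Bigl(\sum_nx_nb_n\Bigr)=\sum_nw(n)|x_n|
$$
form a directed family defining a Hausdorff locally convex topology on $E$. Let $T$ be multiplication by $z$.

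{\bf $T$ is continuous.} Given a weight $w$, set $w'(n)=p_w(Tb_n)$. For $k>j$ we have $w'(n_k+j)=w(n_k+j+1)$. Hence $w'$ is a weight, and $p_w(Tx)\leq p_{w'}(x)$ for all $x\in E$.

{\bf $T$ is hypertransitive.} Let $w$ be a weight and $q$ a polynomial with rational coefficients. Comparing densities, we find $k$ with $q_k=q$ and $w(n_k)=0$. Then $p_w(T^{n_k}1-q)=0$. Such $q$ are dense in $E$, so $1$ is a hypercyclic vector. By \cite{wen}, every non-zero polynomial in a hypercyclic operator on a real or complex topological vector space has dense range. Therefore each non-zero $q=q(T)1\in E$ is hypercyclic.

{\bf $E$ is complete.} A Cauchy net $\{x^\alpha\}$ in $E$ converges coordinatewise to a scalar sequence $x=(x_n)$. Passing to the limit in finite partial sums, we see that for every weight $w$,
$$
\sum_nw(n)|x_n-x_n^\alpha|\to0\quad\text{and}\quad\sum_nw(n)|x_n|<\infty.
$$
It remains to show that $x$ has finite support. Otherwise, we can choose $m_1<m_2<\dots$ in its support such that $n_{k_r}\leq m_r<n_{k_r+1}$ with $k_r\geq2^r$. Put $w(m_r)=1/|x_{m_r}|$, and $w=0$ elsewhere. If $k\geq j$ and $w(n_k+j)\neq0$, then $k$ is one of the $k_r$. So $w$ is a weight, while $\sum_nw(n)|x_n|=\infty$. This contradiction proves Theorem~\ref{count}.

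\section{Open problems and remarks}\label{s7}

Let $A$ and $T$ be as in Theorem~\ref{alg}. The set $\{a\in A:aA=\{0\}\}$ is a proper closed $T$-invariant subspace, and hence it is zero. For $a\neq0$, the kernel and the closure of the range of multiplication by $a$ are $T$-invariant, so they equal $\{0\}$ and $A$ respectively. Thus $A$ is an infinite dimensional commutative Banach algebra without zero divisors and without non-trivial closed ideals. In particular, it has no characters and is radical. For the closed ideal problem, which asks for such algebras, see \cite{dales}.

In the unitization of $A$, the ideal $\{0\}$ is prime and every non-zero closed ideal contains $A$. This is incompatible with the assertion of the preprint \cite{gar} that non-maximal closed prime ideals are always accessible.

The space in Theorem~\ref{main} is built together with the operator, and we have not identified it with a classical space.

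\begin{question} Is every compact set satisfying {\rm(\ref{main}.1)} the spectrum of a hypertransitive operator on $\ell_1$? On $\ell_2$?
\end{question}

The $\ell_1$-norm is used in an essential way in Lemma~\ref{stab}.

\begin{question} Can the algebra in Theorem~\ref{alg} be reflexive as a Banach space?
\end{question}

Finally, Theorem~\ref{count} does not describe all countably dimensional locally convex spaces that support a hypercyclic operator. That question, \cite[Problem~6.1]{ss}, is not settled here.

\end{document}
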